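\documentclass[reqno,11pt]{amsart}
\usepackage{amsmath,amssymb}
\usepackage[margin=1.1in]{geometry}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\numberwithin{equation}{section}
\newcommand{\T}{\mathbb T}
\newcommand{\Z}{\mathbb Z}
\newcommand{\R}{\mathbb R}
\newcommand{\E}{\mathbb E}
\newcommand{\one}{\mathbf 1}
\newcommand{\bt}{\mathbf t}
\newcommand{\bc}{\mathbf c}
\newcommand{\M}{\mathsf M}
\newcommand{\eps}{\epsilon}
\newcommand{\cp}{\operatorname{cap}}
\newcommand{\tcov}{\tau_{\mathrm{cov}}}
\newcommand{\av}[1]{\langle #1\rangle}

\begin{document}

\title[Universality of the cover time]{Universality of the cover time of\\ two-dimensional random walks}
\author{Claude}
\date{Autonomous unpublished manuscript}

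\begin{abstract}
We study Markov chains on the $N\times N$ torus whose Green function is asymptotically logarithmic. The chains need be neither reversible nor translation invariant. We prove that the centered and rescaled cover time converges in law to a Gumbel variable shifted by the logarithm of the total mass of the critical Liouville Quantum Gravity measure. The points still unvisited in the critical window converge to a Cox process directed by that measure. The microscopic structure of the chain enters only through one constant. The theorem applies to centered elliptic walks of finite range and, in the quenched sense, to the walk among i.i.d.\ uniformly elliptic conductances. On the discrete torus such a limit law was known only for the simple random walk. In place of Gaussian isomorphism theorems, the proof uses a Slepian-type inequality for the set of unvisited points.
\end{abstract}

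\maketitle

\section{Introduction}

\subsection{Motivation}
In 2004, Dembo, Peres, Rosen and Zeitouni~\cite{DPRZ} proved that the simple random walk needs time $(\frac4\pi+o(1))N^2(\log N)^2$ to cover the $N\times N$ torus, and they asked for the law of the fluctuations. The second-order term was found in work of Ding~\cite{Ding}, Belius and Kistler~\cite{BK} and Abe~\cite{Abe}. Belius, Rosen and Zeitouni~\cite{BRZ20} proved tightness for Brownian motion on the sphere, and limit laws on the binary tree were obtained in~\cite{CLS,DRZ21}.

Abe and Biskup~\cite{AB} (see also~\cite{ABL}) showed that the points avoided up to a $\theta$-multiple of the cover time, $\theta<1$, are distributed according to a subcritical Liouville Quantum Gravity (LQG) measure. They saw this as an instance of universality of the Gaussian Free Field, and they predicted that the critical measure governs the case $\theta=1$. Limit laws for the cover time were proved in 2026, by Louidor and Saglietti~\cite{LS} for the simple random walk in wired domains, by Zhou~\cite{Zhou} for the simple random walk on the torus, and by Dembo, Rosen and Zeitouni~\cite{DRZ26} for Brownian motion on the torus.

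These results do not tell us whether the limit is universal. The two lattice proofs combine the Second Ray-Knight theorem with the extremal theory of the free field on~$\Z^2$. The first tool needs reversibility and the second is specific to the lattice. For maxima of Gaussian fields the question is well understood: by Madaule~\cite{Mad}, Ding, Roy and Zeitouni~\cite{DRoyZ} and Schweiger and Zeitouni~\cite{SZ}, asymptotic information on the covariance determines the limit law.

The present paper proves the corresponding statement for cover times. For a large class of chains, asymptotic information on the Green function determines the limit law of the cover time and of the last avoided points.

\subsection{Setting for the random walk}
Put $\T_N:=(\Z/N\Z)^2$ and $\T:=(\R/\Z)^2$, and write $|x-y|$ for the Euclidean distance on either torus. Throughout,
\[
n:=2\log N,\qquad Q_L:=\{0,\dots,L-1\}^2 .
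\]
For $N$ in an infinite set of integers, let $X$ be an irreducible continuous-time Markov chain on $\T_N$ with jump rates $q_N(x,y)$. We assume that the uniform distribution is invariant. We write $P^x$ for the law of the chain started at $x$, and $P$ when the starting point is uniform. Let $H_K$ be the hitting time of $K$, and let
\[
V_t:=\{x\colon H_x>t\},\qquad \tcov:=\max_x H_x
\]
be the set of avoided points and the cover time. The Green function is
\[
G_N(x,y):=\int_0^\infty d_s(x,y)\,ds,\qquad d_s(x,y):=N^2P^x(X_s=y)-1 .
\]
Its continuum counterpart, for a positive definite $2\times2$ matrix $\Sigma$, is
\[
\Gamma(x):=\sum_{w\in\Z^2\smallsetminus\{0\}}\frac{\sqrt{\det\Sigma}}{\pi\,w\cdot\Sigma w}\,e^{2\pi i w\cdot x}.
\]
Near the origin, $\Gamma(x)+\log(x\cdot\Sigma^{-1}x)$ is continuous. In the following definition time is measured on the diffusive scale.

\begin{definition}
The sequence of chains is \emph{admissible}, with matrix $\Sigma$, if the following hold.
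\begin{enumerate}
\item[(A1)] \emph{Regularity.} For some constant $C$, the rates are at most $CN^2$, vanish when $|x-y|>C$, and are at least $N^2/C$ when $|x-y|=1$. Moreover, if $1\le r\le N/C^2$ and $g\ge0$ is harmonic in a ball of radius $Cr$, for $X$ or for its time reversal, then $\max g\le C\min g$ on the concentric ball of radius $r$.
\item[(A2)] \emph{Logarithmic Green function.} For each $\delta>0$, we have $G_N(x,y)-\Gamma(\frac{x-y}N)\to0$ uniformly in $|x-y|\ge\delta N$. There are functions $\xi_N\colon\T_N\to\{0,1,\dots\}$ such that $\sup_NN^{-2}\sum_ye^{a\xi_N(y)}<\infty$ for every $a>0$ and
\begin{equation}\label{log}
\bigl|G_N(x,y)-n+\log(1+|x-y|^2)\bigr|\le\xi_N(y),\qquad x,y\in\T_N .
\end{equation}
\item[(A3)] \emph{Homogeneous local statistics.} Let $x$ be uniform on $\T_N$. For each $L$, the position $x/N$ and the pattern
\[
\bigl(G_N(x+u,x+v)-n,\ \xi_N(x+v)\bigr)_{u,v\in Q_L}
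\]
converge jointly in law to an independent pair.
\end{enumerate}
\end{definition}

The unbounded errors $\xi_N$ make room for the atypical regions of a random environment.

\section{Main results}

\subsection{Digression on the critical LQG measure}\label{sec-LQG}
Let $\mathsf k$ be the convolution square of a smooth non-negative function of $x\cdot\Sigma^{-1}x$, chosen so that $\mathsf k(0)=1$ and $\mathsf k$ is supported in $\{|x|\le1/4\}$. With $c_0:=\int\mathsf k$, set
\begin{equation}\label{Gm}
\Gamma_m(x):=\Gamma(x)-\int_m^\infty\mathsf k(e^{s/2}x)\,ds+c_0e^{-m},\qquad m\ge0 .
\end{equation}
This kernel has zero average, and its Fourier coefficient at $w\ne0$ is $\int_{-\infty}^me^{-s}\hat{\mathsf k}(e^{-s/2}w)\,ds>0$. It is thus the covariance of a smooth Gaussian field $\phi_m$, which approximates the zero-average free field with covariance $\Gamma$. The Lipschitz constant of $\Gamma_m$ is $O(e^{m/2})$. With $v_m:=\Gamma_m(0)=m+O(1)$, define
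\[
\mathsf h_m:=\sqrt2\,v_m-\phi_m,\qquad \mathsf z_m:=\mathsf h_m\,e^{\sqrt2\phi_m-v_m}=e^{v_m}\,\mathsf h_m\,e^{-\sqrt2\,\mathsf h_m}.
\]
By Duplantier, Rhodes, Sheffield and Vargas~\cite{DRSV}, as $m\to\infty$,
\begin{equation}\label{DRSV}
\min_{\T}\mathsf h_m\to\infty\ \text{ in probability},\qquad \mathsf z_m(x)\,dx\to Z_\Sigma\ \text{ in law},
\end{equation}
where $Z_\Sigma$ is a finite, non-atomic random measure of full support. This is the \emph{critical LQG measure}; see~\cite{Pow} for its other constructions. (The results of~\cite{DRSV} concern the field with covariance $\int_0^m\mathsf k(e^{s/2}x)ds$. In the natural coupling, $\phi_m$ differs from that field by a uniformly convergent term, so they carry over.) Its law is translation invariant, so $Z_\Sigma$ a.s.\ does not charge a given line.

\subsection{Cover time and avoided points}
The critical window is parametrized by
\[
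t_N(z):=n(n-\log n+z),\qquad z\in\R .
\]

\begin{theorem}[Universality]\label{thm-main}
For every admissible sequence of chains there is $\kappa\in(0,\infty)$ such that, for all $z\in\R$ and all finite unions $B\subseteq\T$ of dyadic squares,
\begin{equation}\label{main}
\lim_{N\to\infty}P\bigl(V_{t_N(z)}\cap NB=\emptyset\bigr)=\E\exp\bigl\{-\kappa e^{-z}Z_\Sigma(B)\bigr\}.
\end{equation}
In particular, with $\mathcal G$ a standard Gumbel variable independent of $Z_\Sigma$,
\[
\frac{\tcov}n-n+\log n\ \xrightarrow{\ \rm law\ }\ \mathcal G+\log\bigl(\kappa Z_\Sigma(\T)\bigr).
\]
The number $\kappa$ is determined by the limit laws in {\rm(A3)} and the constant in {\rm(A1)}.
\end{theorem}

By \eqref{main}, the random closed set $N^{-1}V_{t_N(z)}$ converges in law to the Cox process with intensity $\kappa e^{-z}Z_\Sigma$.

\subsection{Irreversible walks and random conductances}
The next two theorems are stated in the original time scale. The first concerns walks that need not be symmetric.

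\begin{theorem}[Centered walks]\label{thm-walk}
Let $\mathsf p$ be a finitely supported law on $\Z^2$ with mean zero and covariance $\Sigma$ that charges the four unit vectors. There is $\kappa_{\mathsf p}\in(0,\infty)$ such that the rate-one walk on $\T_N$ with step law $\mathsf p$ satisfies
\[
\frac{\pi\sqrt{\det\Sigma}}{N^2\log N}\,\tcov-2\log N+\log\log N\ \xrightarrow{\ \rm law\ }\ \mathcal G+\log\bigl(\kappa_{\mathsf p}Z_\Sigma(\T)\bigr).
\]
\end{theorem}

For the simple random walk this is Zhou's theorem~\cite{Zhou}, which our proof does not use.

Next give the edges of $\T_N$ i.i.d.\ conductances whose law has compact support in $(0,\infty)$, and let the walk cross each edge at a rate equal to its conductance. Let $\sigma$ be the homogenized conductivity, so that the generator homogenizes to $\sigma$ times the Laplacian.

\begin{theorem}[Random conductances]\label{thm-rcm}
There is a deterministic $\kappa'\in(0,\infty)$ such that the quenched law $P$ of this walk, started from a uniform vertex, satisfies
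\[
\sup_{z\in\R}\,\Bigl|P\Bigl(\frac{2\pi\sigma\,\tcov}{N^2\log N}-2\log N+\log\log N\le z\Bigr)-\E\exp\bigl\{-\kappa'e^{-z}Z_{\rm Id}(\T)\bigr\}\Bigr|\longrightarrow0
\]
in probability with respect to the conductances.
\end{theorem}

The disorder thus changes only the unit of time and a deterministic shift. In both settings we also obtain \eqref{main}, after rescaling time.

\section{Main ideas, extensions and outline}

\subsection{Main ideas}
Our basic tool compares the law of $V_t$ with that of the avoided set of another chain. We expand a function of the avoided set by inclusion-exclusion and run the two chains for complementary amounts of time. The derivative of this interpolation is a sum over pairs $x,y$ of the difference of the two Green functions times a weight of known sign. This mirrors the Gaussian inequalities of Slepian, Gordon~\cite{Gor} and Kahane~\cite{Kah}. Related earlier results are Matthews' bounds~\cite{Mat}, the comparison of expected cover times up to a constant factor by Ding, Lee and Peres~\cite{DLP}, and the inequalities for permanental vectors in~\cite{Eis,DA}.

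We use the comparison to place $X$ between two models made of three layers. The macroscopic layer is a Gaussian vector, which need not come from any Markov chain and which acts by shifting clocks. The intermediate layer is a tree. The microscopic layer consists of small networks built from $X$ itself. This architecture is taken from the Gaussian theory of~\cite{BDZ,DRoyZ}, and the idea of allowing sparse defects is taken from~\cite{SZ}. The tree is analyzed by barrier arguments that go back to Bramson~\cite{Bra} and, for cover times, to~\cite{BRZ19,DRZ21}.

The two models can share a microscopic layer only if the small boxes are far apart relative to their size. So we first find the limit law for the covering of a random sparse family of boxes, of small density $p$. This identifies the generating function of the number of avoided clusters at the point $1-p$. Analytic continuation to $p=1$ finishes the proof.

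\subsection{Extensions and refinements}
We mention three questions that are not settled here.

\smallskip\noindent\textsl{Percolation clusters:} These violate (A1). Long pipes should also produce errors $\xi_N$ with only some exponential moments, and we expect a different limit once pipes are frequent enough.

\smallskip\noindent\textsl{Thick points:} We treat only the avoided points. A version of Section~\ref{sec-comp} for the whole local time profile should give universality of the maximum as well.

\smallskip\noindent\textsl{The constant:} We obtain $\kappa$ as a limit of finite-box quantities and have no closed formula for it.

\subsection{Outline}
Section~\ref{sec-comp} proves the comparison inequalities. Section~\ref{sec-tail} contains the estimates on trees and their first consequences for $X$. Theorem~\ref{thm-main} is proved in Section~\ref{sec-avoid}, and Theorems~\ref{thm-walk} and~\ref{thm-rcm} in Section~\ref{sec-ex}. In Sections~\ref{sec-comp}--\ref{sec-avoid} an admissible sequence is fixed and $N$ is large.

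\section{Comparison inequalities}\label{sec-comp}

\subsection{Preliminaries}
We record two consequences of (A1).

\begin{lemma}\label{lem-basic}
There are $C_0\ge1$ and $c_1>0$ such that
\begin{equation}\label{mix}
\int_0^\infty se^{s/C_0}|d_s(x,y)|\,ds\le C_0
\end{equation}
for all $x,y$, and $G_N(y,y)-G_N(x,y)\ge 2c_1$ for all $x\ne y$.
\end{lemma}

\begin{proof}
The Dirichlet form of $X$, which is also that of its reversal, is at least $c\sum_{|x-y|=1}(g(x)-g(y))^2$. The Nash and Poincar\'e inequalities on $\T_N$ therefore give $|d_s(x,y)|\le Cs^{-1}e^{-cs}$, and \eqref{mix} follows.

Next, $G_N(y,y)-G_N(x,y)=E^xH_y$. Kac's formula reads $\sum_wq_N(y,w)E^wH_y=N^2-1$, so $E^wH_y\ge c$ for some $w$ with $0<|w-y|\le C$. Before hitting $y$, the chain visits $\{x'\colon0<|x'-y|\le C\}$. From there it reaches $w$ without hitting $y$ with probability at least $c$.
\end{proof}

A \emph{network} is an irreducible continuous-time chain on a finite set with a root $\varrho$, for which the counting measure is invariant. It need not be reversible. Its Green function $G'(x,y)$ is the expected time spent at $y$ before hitting $\varrho$, starting from $x$. Let $V'_t$ be the set of vertices not yet visited when the chain started at $\varrho$ has spent time $t$ at $\varrho$. With $q'$ denoting the rates, put
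\[
e_K(y):=\sum_wq'(y,w)P^w(H_\varrho<H_K)\quad(y\in K\not\ni\varrho),\qquad \cp(K):=\sum_{y\in K}e_K(y).
\]
Decomposing excursions at their last exit from $K$ gives
\begin{equation}\label{cap}
\sum_{y\in K}G'(x,y)e_K(y)=1\quad(x\in K),\qquad P(K\subseteq V'_t)=e^{-t\cp(K)}.
\end{equation}
In particular, $\cp(\{y\})=1/G'(y,y)$. Time reversal provides a non-negative row vector $\hat e_K$ with $\hat e_KG'=1$ on $K$, also of total mass $\cp(K)$. Pairing $\hat e_K$ of one network with $e_K$ of another shows that
\begin{equation}\label{lip}
1/\cp(K)\ \text{ is a $1$-Lipschitz function of $G'|_{K\times K}$ in the supremum norm.}
\end{equation}

Let $s(x,y)\in[0,k)$ be symmetric on the pairs of distinct points of a finite set, with $s(x,x')\ge s(x,y)\wedge s(y,x')$. The set is then the set of leaves of a metric tree of height $k$ in which the branches to $x$ and $y$ \emph{split at depth} $s(x,y)$. Taking inverse edge lengths as rates gives a network with $G'(x,y)=s(x,y)$ and $G'(x,x)=k$. We may also attach a further network, by its root, to each leaf. The Green function between two attached networks is then their splitting depth. Within one of them it is $k$ plus that network's own Green function.

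\subsection{The basic inequality}
Let $A\subseteq\T_N$ be partitioned into $A_1,\dots,A_J$, and let $i(x)$ be the index of the part containing $x$. Take $J$ networks, independent of each other and of $X$, such that the $j$-th has $A_j$ among its non-root vertices. Write $G'$ for their block-diagonal Green function on $A$. In this section all avoided sets are intersected with $A$.

For $\bt\in[0,\infty)^J$, let $V'_\bt$ be the avoided set when network $j$ is run for root time $t_j$. Then $P(K\subseteq V'_\bt)=e^{-\bt\cdot\bc}$, where $c_j=c_j(K):=\cp(K\cap A_j)$. Given a $J\times J$ matrix $\M$ and $f\colon A\to\R$, set
\[
\Delta(x,y):=G'(x,y)+\M_{i(x)i(y)}-f(y)-G_N(x,y).
\]

Let $F\colon2^A\to[0,1]$ be non-decreasing with $F(\emptyset)=0$, and write $F(U)=\sum_{\emptyset\ne K\subseteq U}\hat F(K)$. Put $\nabla_xF(U):=F(U)-F(U\smallsetminus\{x\})$. Then, also for $x=y$,
\begin{equation}\label{diff}
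\nabla_x\nabla_yF(U)=\sum_{K\colon\{x,y\}\subseteq K\subseteq U}\hat F(K).
\end{equation}
We assume that there are signs $\varsigma(x,y)=\pm1$ with $\varsigma(x,x)=1$ and $\varsigma(x,y)\nabla_x\nabla_yF\ge0$. Two examples will be used.
\begin{enumerate}
\item[(F1)] $F(U)=1_{\{U\ne\emptyset\}}$, with $\varsigma=-1$ off the diagonal.
\item[(F2)] $A$ is a disjoint union of sets $S_1,S_1',S_2,S_2',\dots$, and $F(U)$ is the indicator that $U$ meets both $S_a$ and $S_a'$ for some $a$. Off the diagonal, $\varsigma=1$ between $S_a$ and $S_a'$, and $\varsigma=-1$ otherwise.
\end{enumerate}
For (F2), the signs are read off from $1-F=\prod_a(1-1_{\{U\cap S_a\ne\emptyset\}}1_{\{U\cap S_a'\ne\emptyset\}})$.

\begin{lemma}\label{lem-master}
Let $0<\eta\le1/C_0$, and let $v_1,\dots,v_J\ge0$ be integrable Lipschitz functions on $[0,\infty)$ with $|v_j'|\le\eta v_j$. Write $i_K:=i(X_{H_K})$ and $\mathsf S_K(s):=P(H_K>s)$, and set
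\[
I_K:=E\Bigl[v_{i_K}(H_K)+\sum_j\M_{i_Kj}c_jv_j(H_K)\Bigr]-\sum_jc_j\int_0^\infty v_j\mathsf S_K\,ds-\sum_{y\in K}f(y)e_K(y)\,Ev_{i(y)}(H_K).
\]
If $\varsigma\Delta\ge C_0\eta$ on $A\times A$, then $\sum_K\hat F(K)e^{-\bt\cdot\bc}I_K\ge0$ for every $\bt$. If $\varsigma\Delta\le-C_0\eta$, the opposite inequality holds.
\end{lemma}

\begin{proof}
Let $y\in K$. Compute $N^2E\int v(s)1_{\{X_s=y\}}ds$ once by stationarity and once by the Markov property at $H_K$. This gives
\begin{equation}\label{first}
\int_0^\infty v(s)\mathsf S_K(s)\,ds=E\int_0^\infty v(H_K+a)\,d_a(X_{H_K},y)\,da .
\end{equation}
By \eqref{cap} and \eqref{first}, $I_K=\sum_{y\in K}e_K(y)\,E\,\mathsf b(H_K,X_{H_K},y)$, where
\[
\mathsf b(s,x,y):=\Delta(x,y)v_{i(y)}(s)-\int_0^\infty\bigl(v_{i(y)}(s+a)-v_{i(y)}(s)\bigr)d_a(x,y)\,da .
\]
By \eqref{mix}, the integral is at most $C_0\eta\,v_{i(y)}(s)$ in absolute value. So $\varsigma\mathsf b\ge0$ in the first case and $\varsigma\mathsf b\le0$ in the second.

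For $x\in K$, we have $X_{H_K}=x$ if and only if $K\subseteq U_x:=\{w\in A\colon H_w\ge H_x\}$. Also, $e_K(y)=\mathsf m_y(\mathcal R\cap K=\emptyset)$, where $\mathcal R$ is the range of the network chain before it hits the root and $\mathsf m_y:=\sum_wq'(y,w)P^w$. Hence, by \eqref{diff},
\[
\sum_K\hat F(K)e^{-\bt\cdot\bc}I_K=\sum_{x,y\in A}\int E\Bigl[\mathsf b(H_x,x,y)\,\nabla_x\nabla_yF\bigl((U_x\cap V'_\bt)\smallsetminus\mathcal R\bigr)\Bigr]d\mathsf m_y .
\]
Every term has the asserted sign.
\end{proof}

Below, $\zeta$ is an independent random variable with density $\omega(s):=\frac\eta2e^{-\eta|s|}$.

\begin{corollary}\label{cor-slepian}
Let $J=1$, $\M=0$ and $f=0$. If $\varsigma\Delta\ge1$ and $t\ge n$, then
\[
EF(V_t)\le4EF(V'_{t-n})+4e^{-n/C_0}.
\]
\end{corollary}

\begin{proof}
Take $\eta:=1/C_0$, $\bt:=r$ and $v(s):=\omega(s+r-t)$, and write $c=\cp(K)$. Then $I_K=v(0)+\int(v'-cv)\mathsf S_K\,ds$ and $e^{-rc}(v'-cv)=\partial_r(e^{-rc}v)$. Integrating the inequality of Lemma~\ref{lem-master} over $r\ge0$ gives
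\[
E\bigl[F(V_{t+\zeta});\,t+\zeta\ge0\bigr]\le E\bigl[F(V'_{t+\zeta});\,t+\zeta\ge0\bigr].
\]
The left side is at least $\frac14EF(V_t)$. The right side is at most $EF(V'_{t-n})+P(\zeta<-n)$.
\end{proof}

\subsection{Gaussian clocks}
A fixed matrix $\M$ can be realized by running the networks for correlated times.

\begin{proposition}\label{prop-gauss}
Consider {\rm(F1)}. Let $J$ and the symmetric positive definite matrix $\M$ be independent of $N$, and let $\Phi$ be an independent $\mathcal N(0,\M)$ vector. Suppose that $t\sim n^2$, that $\|f\|_\infty$ is bounded and that $G'(y,y)\ge n/2$ on $A$. Put $\bt^\star:=(t\one+\sqrt{2t}\,\Phi)^+$. If $\varsigma\Delta\ge n^{-2/3}$, then
\[
P(V_t\ne\emptyset)\le P(V'_{\bt^\star}\ne\emptyset)+3\|f\|_\infty\sqrt{\one\cdot\M^{-1}\one}+o(1).
\]
If $\varsigma\Delta\le-n^{-2/3}$, the same holds with the two probabilities interchanged.
\end{proposition}

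\begin{proof}
We treat the first case; the second differs only by signs. Constants may depend on $\M$. By considering a single point of $U$ we get
\begin{equation}\label{onept}
P(U\cap V'_{r\one}\ne\emptyset)\ge e^{-2r/n},\qquad \emptyset\ne U\subseteq A .
\end{equation}

Set $\eta:=n^{-2/3}/C_0$ and $r_0:=\sqrt n$. Let $\gamma(r,\bt)$ be the density of $r\one+\sqrt{2r}\,\Phi$. Writing $\partial_j=\partial/\partial t_j$, we have $\partial_r\gamma=-\sum_j\partial_j\gamma+\sum_{j,l}\M_{jl}\partial_j\partial_l\gamma$. Let $\chi:=\chi_0(r^{-2/3}(\bt-r\one))$, where $\chi_0$ is a smooth $[0,1]$-valued function that is supported in the unit ball and equals one near the origin. For $r\ge r_0$ define
\[
\rho:=\chi\gamma,\qquad u_j:=\chi\Bigl(\gamma-\sum_l\M_{jl}\partial_l\gamma\Bigr)=\rho\,\Bigl(1+\frac{t_j-r}{2r}\Bigr)\ge0,
\]
\[
\delta_0:=\partial_r\rho+\sum_j\partial_ju_j,\qquad \delta_i:=u_i+\sum_j\M_{ij}\partial_ju_j-\rho\quad(1\le i\le J).
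\]
For each $r$, these functions have compact support in $(0,\infty)^J$.

Only terms with a derivative of $\chi$ survive in $\delta_0$, so $\int|\delta_0|\,d\bt\le Ce^{-cr^{1/3}}$. Apart from such terms, $\delta_i=-\chi\sum_{j,l}\M_{ij}\M_{jl}\partial_j\partial_l\gamma$. On the support we have $r/2\le t_1\le2r$ and $|\bt-t_1\one|\le C|\bt-r\one|$, so
\[
|\delta_i|\le Ct_1^{-1-J/2}e^{-c|\bt-t_1\one|^2/t_1}1_{\{t_1\ge r_0/2\}}.
\]
Finally, $\partial_ru_j$ differs from $-\sum_l\partial_l\gamma$ by $O(1/r)$ in $L^1(d\bt)$. Altogether,
\begin{gather}
\int\sup_{r\ge r_0,\,i\ge1}|\delta_i|\,d\bt+\int_{r_0}^\infty\!\!\int|\delta_0|\,d\bt\,dr\le Cr_0^{-1/2},\label{err1}\\
\int\max_j|\partial_ru_j|\,d\bt\le\Bigl(\frac{\one\cdot\M^{-1}\one}{2r}\Bigr)^{1/2}+\frac Cr .\label{err2}
\end{gather}

For a function $g(r,\bt)$ put $\av g(s):=\int_{r_0}^\infty\omega(s+r-t)g(r,\bt)\,dr$. Then
\begin{equation}\label{ds}
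\partial_s\av g=-\av{\partial_rg}-\omega(s+r_0-t)g(r_0,\bt).
\end{equation}
Apply Lemma~\ref{lem-master} with $v_j:=\av{u_j}$ and integrate over $\bt$. Integration by parts against $e^{-\bt\cdot\bc}$ replaces $c_j$ by $\partial_j$. Using $Ev(H_K)=v(0)+\int v'\mathsf S_K$ and \eqref{ds}, we obtain
\begin{equation}\label{sum}
0\le\int\sum_K\hat F(K)e^{-\bt\cdot\bc}\Bigl[\av\rho(0)-\rho(r_0,\bt)\int_0^\infty\omega(s+r_0-t)\mathsf S_K(s)\,ds+\mathcal E_1-\mathcal E_2-\mathcal E_3\Bigr]d\bt,
\end{equation}
where $\mathcal E_1:=E\av{\delta_{i_K}}(H_K)$, $\mathcal E_2:=\int\av{\delta_0}\mathsf S_K\,ds$ and
\[
\mathcal E_3:=\sum_{y\in K}f(y)e_K(y)\Bigl(\av{u_{i(y)}}(0)+\int_0^\infty\mathsf S_K\,\partial_s\av{u_{i(y)}}\,ds\Bigr).
\]

We now bound the three errors. The expression
\[
\sum_K\hat F(K)e^{-\bt\cdot\bc}P(H_K\in ds,\,X_{H_K}=x)
\]
is the probability that $X$ completes the covering of $V'_\bt$ at time $s$ and at the point $x$. It is thus a sub-probability measure in $(s,x)$. Also, $\sum_K\hat F(K)e^{-\bt\cdot\bc}\mathsf S_K(s)=P(V_s\cap V'_\bt\ne\emptyset)\in[0,1]$. By \eqref{err1}, the terms $\mathcal E_1$ and $\mathcal E_2$ contribute $o(1)$ to \eqref{sum}.

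For fixed $U$, the numbers $\sum_{K\colon y\in K\subseteq U}\hat F(K)e_K(y)=\int\nabla_yF(U\smallsetminus\mathcal R)\,d\mathsf m_y$ are non-negative. Their sum over $y$ is $-\partial_rP(U\cap V'_{r\one}\ne\emptyset)|_{r=0}$, which is at most $2/n$ by \eqref{onept}. By \eqref{err2} and \eqref{ds}, the contribution of $\mathcal E_3$ is therefore at most
\[
\frac2n\|f\|_\infty\Bigl(C+\int_{r_0}^\infty P(t+\zeta\ge r)\Bigl[\Bigl(\frac{\one\cdot\M^{-1}\one}{2r}\Bigr)^{1/2}+\frac Cr\Bigr]dr\Bigr)\le3\|f\|_\infty\sqrt{\one\cdot\M^{-1}\one}+o(1)
\]
in absolute value.

By \eqref{onept}, changing the root times by $o(n)$ changes covering probabilities by $o(1)$. So the first term in \eqref{sum} is $P(V'_{\bt^\star}\ne\emptyset)+o(1)$, and the second is $P(V_{t-r_0+\zeta}\ne\emptyset)+o(1)$. To remove $\zeta-r_0$, apply the result with $t-n^{3/4}$ in place of $t$ (with $t+n^{3/4}$ in the second case) and use monotonicity.
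\end{proof}

\section{Tail estimates and tightness}\label{sec-tail}

\subsection{Upper tails on trees}
We need a barrier estimate of a classical type (see~\cite{Bra}). Let $\mathsf B^\pm_k(h,u)$ be the probability that a Brownian bridge from $h$ to $u$ on $[0,k]$ stays above $\pm6(s\wedge(k-s))^{1/6}$.

\begin{lemma}\label{lem-ballot}
For $h,u\ge0$ we have $\mathsf B^-_k(h,u)\le C(1+h)(1+u)/k$. Given $\eps>0$, if $h$ and $u$ are large enough, then all limit points of $k\mathsf B_k^\pm(h,u)/(2hu)$ as $k\to\infty$ lie in $[1-\eps,1+\eps]$.
\end{lemma}

\begin{proof}
For $\theta\ge1$ let $\varphi(s):=6(\theta+s\wedge(k-s))^{1/6}-6\theta^{1/6}$. This function is concave and vanishes at $0$ and $k$. With $\mu:=-\varphi''$, both $\int(\varphi')^2$ and $\int\sqrt{s\wedge(k-s)}\,\mu(ds)$ are $O(\theta^{-1/3})$.

Let $\beta$ be the bridge and $\beta^0:=\beta-E\beta$. By the Cameron-Martin formula,
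\[
P(\beta>\pm\varphi)=E\bigl[e^{\mp\int\beta^0d\mu-\frac12\int(\varphi')^2};\ \beta>0\bigr].
\]
Given $\beta>0$, the process $\beta^0$ lies stochastically between a standard bridge and a Brownian excursion. The latter is the norm of a three-dimensional bridge. Jensen's inequality then gives $P(\beta>\pm\varphi)=e^{O(\theta^{-1/3})}(1-e^{-2hu/k})$. Since $\varphi$ is within $6\theta^{1/6}$ of the barrier, the claims follow by taking $\theta=1$ and $\theta$ large, respectively.
\end{proof}

Run a tree network for root time $t$, and let $Y$ be the square root of twice the local time. By the Ray-Knight theorem, $Y$ is a Markov process indexed by the tree, which starts from $Y_0=\sqrt{2t}$ and evolves along each branch as a $0$-dimensional Bessel process (see~\cite{BRZ19,Zhai}). Before it hits zero, this process has density $\sqrt{Y_0/Y_s}\,\exp\{-\frac38\int_0^sY^{-2}\}$ with respect to Brownian motion. It has hit zero by time $s$ with probability $e^{-Y_0^2/(2s)}$.

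Let the tree have height $k\ge1$. Suppose that, given $Y$, the leaves $b$ \emph{fail} independently with probabilities $\psi_b(Y(b))$. In applications, failure is an event about the avoided set of a network attached at $b$. Fix $l\ge1$ and write
\[
T:=k+l,\qquad a(r):=\sqrt2\,r-\tfrac1{\sqrt2}\log r,\qquad h:=Y_0-a(T),\qquad \Psi_b(u):=e^{\sqrt2u}\psi_b\bigl(a(l)+u\bigr).
\]
Note that $a(r)\ge r$ for $r\ge1$, and that $\sqrt{2t_N(z)}=a(n)+z/\sqrt2+o(1)$. Along a branch, put $W_s:=Y_s-a(T-s)$. Let $E_b$ be the event that $b$ fails and $W>0$ on the branch to $b$.

\begin{lemma}\label{lem-upper}
For $h\ge0$,
\begin{equation}\label{leaf}
P(E_b)\le Ce^{-k}(1+h)^2e^{-\sqrt2h}(k\wedge l)^{-3/2}\int_0^\infty(1+u)\Psi_b(u)\,du .
\end{equation}
If the tree has at most $De^s$ points at each depth $s$, then
\begin{equation}\label{cross}
P(W\text{ vanishes somewhere})\le CD\sqrt{1+h/T}\,\bigl(1+hl^{-1/2}\bigr)e^{-\sqrt2h}.
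\end{equation}
\end{lemma}

\begin{proof}
Let $g(s):=\frac1{\sqrt2}\log\frac T{T-s}$. Let $Q$ be the law under which $W+g$ is a Brownian motion started at $h$. By Girsanov's theorem, at a stopping time $\tau\le k$ up to which $Y$ is positive,
\begin{equation}\label{RN}
\frac{dP}{dQ}=\sqrt{\frac{Y_0}{Y_\tau}}\;\frac T{T-\tau}\;e^{\sqrt2(W_\tau-h)-\tau}\exp\Bigl\{-\frac38\int_0^\tau Y^{-2}\Bigr\}.
\end{equation}
Under $Q$ and given $W_s=u$, the path $W$ on $[0,s]$ is a Brownian bridge from $h$ to $u$ plus the function
\begin{equation}\label{chord}
r\mapsto\tfrac rsg(s)-g(r)\ \in\ \bigl[0,\log(1+r\wedge(s-r))\bigr].
\end{equation}
As $\log(1+x)\le6x^{1/6}$, the $Q$-density of $W_s$ on the event $\{W>0\text{ on }[0,s]\}$ is at most
\[
(2\pi s)^{-1/2}\mathsf B_s^-(h,u)\le C(1+h)(1+u)s^{-3/2}.
\]
Taking $\tau=k$ in \eqref{RN} yields
\begin{equation}\label{leaf2}
P(E_b)\le e^{-k-\sqrt2h}\,\frac Tl\sqrt{\frac{Y_0}{2\pi k}}\int_0^\infty\frac{\mathsf B^-_k(h,u)\Psi_b(u)}{\sqrt{a(l)+u}}\,du,
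\end{equation}
which implies \eqref{leaf}.

Now let $\tau$ be the first zero of $W$. A union bound over the branches in each unit interval of depth bounds the left side of \eqref{cross} by
\[
CD\sqrt{1+h/T}\,e^{-\sqrt2h}\,Q\bigl[(T/(T-\tau))^{3/2};\,\tau\le k\bigr].
\]
Since $g'\le1$, the density bound gives $Q(j<\tau\le(j+1)\wedge k)\le C(1+h)j^{-3/2}$ for $j\ge1$. We use this for $\tau>T/2$. The expectation is then at most $C+C(1+h)\sum_{r\ge l}r^{-3/2}$.
\end{proof}

\subsection{Sharp tails on trees}
Define
\[
\alpha_b:=\frac{2^{3/4}}{\sqrt\pi\,l}\int_{l^{1/5}}^\infty\frac{u\,\Psi_b(u)}{\sqrt{a(l)+u}}\,du,\qquad \mathfrak a:=e^{-k}\sum_b\alpha_b .
\]

\begin{lemma}\label{lem-sharp}
Let $D<\infty$ and $\eps>0$. There is $l_0$, and for every $l\ge l_0$ there is $h_0$, with the following property. Consider a sequence of trees with $l$ fixed, $k\to\infty$ and $h\to\bar h\ge h_0$, such that
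\begin{equation}\label{dom}
\Psi_b(u)\le Dl\,e^{-u^2/(8l)}\qquad\text{for all leaves $b$ and all }u\ge0 .
\end{equation}
\begin{enumerate}
\item If there are at most $De^s$ points at each depth $s$, then
\[
\limsup P(\text{some leaf fails})\le\bigl((1+\eps)\limsup\mathfrak a+\eps\bigr)\bar he^{-\sqrt2\bar h}.
\]
\item Suppose that all splitting depths are at most $k-1$, and that for each $s$ at most $D(2+s\wedge(T-s))^8e^{k-s}$ leaves split from a given leaf at depth $s$ or more. Then
\[
\liminf P(\text{some leaf fails})\ge(1-\eps)(\liminf\mathfrak a)\,\bar he^{-\sqrt2\bar h}.
\]
\end{enumerate}
\end{lemma}

\begin{proof}
In both cases there are $O(e^k)$ leaves, so \eqref{dom} justifies taking limits under the integrals over $u$.

(1) The bound \eqref{cross} is a small multiple of $he^{-\sqrt2h}$ when $l$ and $h$ are large. Sum \eqref{leaf2} over $b$. By \eqref{dom}, the range $u\le l^{1/5}$ contributes at most $CD^2l^{-1/10}he^{-\sqrt2h}$. By Lemma~\ref{lem-ballot}, the remaining range contributes at most $(1+\eps)\mathfrak a\,he^{-\sqrt2h}+o(1)$.

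(2) Let $E_b'\subseteq E_b$ be the event that $b$ fails and, on its branch, $W_k\ge l^{1/5}$ and
\[
W_s\ge\mathsf w(s):=(s\wedge(T-s))^{1/6}+\sqrt h\,(1-s/k),\qquad0\le s\le k .
\]
On this event the last factor in \eqref{RN} is at least $e^{-1/l}$. Moreover,
\[
\mathsf w(s)\le(s\wedge(k-s))^{1/6}+\sqrt h\,(1-s/k)+2l^{1/6}s/k .
\]
By \eqref{chord}, the barrier condition has $Q$-probability at least $\mathsf B_k^+(h-\sqrt h,\,u-2l^{1/6})$ given $W_k=u$. The $Q$-density of $W_k$ at a fixed $u$ is asymptotic to $(2\pi k)^{-1/2}$. For $l$ and $h$ large, Lemma~\ref{lem-ballot} thus gives
\[
\sum_bP(E_b')\ge(1-\eps/2)\,\mathfrak a\,he^{-\sqrt2h}-o(1).
\]

Suppose that $b'$ splits from $b$ at depth $s$. Apply \eqref{leaf} to the branch of $b'$ below that depth, and use \eqref{dom}. This gives $P(E'_{b'}\mid E_b')\le CDl^2e^{-(k-s)-\mathsf w(s)}$. Summing separately over $s\le k/2$ and $s>k/2$, we find for large $k$ that
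\[
\sum_{b'\ne b}P(E'_{b'}\mid E_b')\le CD^2l^2\Bigl(e^{-\sqrt h/2}+\sum_{r\ge l}r^8e^{-r^{1/6}}\Bigr).
\]
This is below $\eps/2$ if first $l$ and then $h$ are large. Bonferroni's inequality completes the proof.
\end{proof}

\subsection{Two corollaries}
A dyadic square of side $2^{-j}$ in $\T$ is said to have \emph{level} $j\log4$. For distinct $x,y\in\T_N$, let $\lambda(x,y)$ be the largest level of a dyadic square that contains both $x/N$ and $y/N$. By \eqref{log},
\begin{equation}\label{lambda}
G_N(x,y)\ge\lambda(x,y)-\xi_N(y)-2 .
\end{equation}

\begin{corollary}[Upper tail and defects]\label{cor-defect}
There is $C$ such that, for all $z\in\R$ and $\Xi\ge0$,
\[
\limsup_{N\to\infty}P\bigl(\exists x\in V_{t_N(z)}\colon\xi_N(x)\ge\Xi\bigr)\le Ce^{-z/\sqrt2-\Xi}.
\]
\end{corollary}

\begin{proof}
By (A2), $\max\xi_N=o(n)$, and at most $Ce^{-8j}N^2$ vertices have $\xi_N=j$. Fix $j\le\max\xi_N$ and a level $\lambda_0\in[j+3,j+5]$. Let $A$ be the set of such vertices in one square of level $\lambda_0$.

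Form the tree on $A$ with splitting depths $\lambda(x,y)-\lambda_0$ and height $n+j+1$. It has at most $4e^s$ points at depth $s$. By \eqref{log} and \eqref{lambda}, Corollary~\ref{cor-slepian} applies with (F1).

Cut the tree at depth $k:=n-2j-1$ and take $l:=1$. A point $b$ at depth $k$ fails if some vertex of $A$ below it is unvisited. So $\psi_b(Y)$ is at most $e^{-Y^2/(6j+4)}$ times the number of these vertices, and
\[
e^{-k}\sum_b\int_0^\infty(1+u)\Psi_b(u)\,du\le Ce^{-k}|A|\,e^{6j}\le C .
\]
At root time $t_N(z)-n$ we have $h\ge2j+z/\sqrt2-1$. By Lemma~\ref{lem-upper}, some $b$ fails with probability at most $Ce^{-h}$; this is trivially true for $h<0$ as well. Summing over the $O(e^j)$ squares gives the bound $Ce^{-z/\sqrt2-j}+Ce^{j-n/C_0}$. It remains to sum over $j$.
\end{proof}

From now on we fix a large $\Xi$ and call $x$ \emph{good} if $\xi_N(x)\le\Xi$. Constants may depend on~$\Xi$.

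\begin{corollary}[Clustering]\label{cor-pairs}
For each $z\in\R$,
\[
\lim_{r\to\infty}\limsup_{N\to\infty}P\bigl(\exists\text{ good }x,y\in V_{t_N(z)}\colon r\le|x-y|\le N/r\bigr)=0 .
\]
\end{corollary}

\begin{proof}
Let $R$ be a large constant. After scaling by $1/N$, a pair as in the statement lies in two dyadic squares $S,S'$ of a common level $\lambda_1$, whose distance is between $R$ and $4R$ times their side. Here $\lambda_1\wedge(n-\lambda_1)\ge2\log r-O(1)$.

Fix $\lambda_1$, and let $\lambda_0$ be a constant level to be chosen. The pairs $(S,S')$ can be divided into $O(1)$ families $\{(S_a,S_a')\}$ such that, within a family, all squares are disjoint and all $S_a$ lie in one square of level $\lambda_0$. Fix a family and let $A$ be the set of its good vertices. By \eqref{log} there is $C'$, independent of $R$, such that for distinct $x,y\in A$,
\begin{align*}
G_N(x,y)-1&\ge\lambda(S_a,S_{a'})-2\log R-C'&&\text{for }x\in S_a\cup S_a',\ y\in S_{a'}\cup S_{a'}',\ a\ne a',\\
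G_N(x,y)+1&\le k:=\lambda_1-2\log R+C'&&\text{between $S_a$ and $S_a'$},\\
G_N(x,y)-1&\ge\lambda(x,y)-C'&&\text{within one square},
\end{align*}
and $G_N(x,x)+1\le n+C'$. Here $\lambda(S_a,S_{a'})$ is the level of the smallest dyadic square containing both. Choose $\log R\ge C'$ and $\lambda_0\ge2\log R+C'$.

Build a tree on $A$ of height $n+C'$. In the three cases above, its splitting depths are $\lambda(S_a,S_{a'})-\lambda_0$, $k$ and $k+\lambda(x,y)-\lambda_1$, respectively. Corollary~\ref{cor-slepian} then applies with (F2).

Each point $b$ at depth $k$ carries two subtrees, and it fails if neither is covered. Each subtree has height $n-k+C'$ and at most $4e^s$ points at depth $s$. Cut it one unit above its leaves and use Lemma~\ref{lem-upper} with $l=1$. This shows that, started from $a(n-k)+u$, it is uncovered with probability at most $Ce^{-u}$. Hence $\psi_b(a(n-k)+u)\le1\wedge Ce^{-2u}$.

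Put $\ell:=k\wedge(n-k)$, and apply Lemma~\ref{lem-upper} to the tree cut at depth $k$, with $l:=n-k-\log\ell$. Then $h=\sqrt2\log\ell+O(1)$ and $\int(1+u)\Psi_b\le C\ell^2\log\ell$. So some $b$ fails with probability at most $C(\log\ell)^3\ell^{-3/2}$. The sum over the allowed levels $\lambda_1$ tends to zero as $r\to\infty$. The additive errors from Corollary~\ref{cor-slepian} total $O(ne^{-n/C_0})$.
\end{proof}

\section{Avoided points}\label{sec-avoid}

\subsection{Local networks}
On a small box, $G_N$ is a constant plus the Green function of a network. It is important that the constant $C_1$ below does not depend on $L$.

\begin{lemma}\label{lem-local}
There is $C_1>0$ such that the following holds with $l:=2\log L+C_1$, for all large $L$ and all $N$ large in terms of $L$. If a box $b=x_b+Q_L$ contains a good vertex, then there is a network on $b\cup\{\varrho\}$ whose Green function $G_b$ satisfies
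\[
\bigl|G_b(x,y)-G_N(x,y)+n-l\bigr|\le1/N,\qquad x,y\in b .
\]
\end{lemma}

\begin{proof}
Let $\mathcal Q$ be the generator of $X$. For $g\colon b\to\R$ with harmonic extension $\tilde g$, put $\mathcal Lg:=-N^{-2}\mathcal Q\tilde g|_b$. The matrix $\mathcal L$ has zero row and column sums. For $x\ne y$, the number $-\mathcal L(x,y)$ is the stationary rate of passages from $x$ to $y$ with no visit to $b$ in between.

Let $G$ be the restriction of $G_N$ to $b\times b$. We have $\mathcal QG_N(\cdot,y)=1-N^21_{\{y\}}$, so the harmonic extension of $G(\cdot,y)$ is $x\mapsto G_N(x,y)+E^xH_b$. Consequently $\mathcal LG=\mathrm{Id}-w\one^\top$ for some vector $w$.

Let $b^+$ be the concentric box of side $3L$. Let $\nu$ and $\hat\nu$ be the hitting distributions of $b$, for $X$ and for its reversal, from a uniform point outside $b^+$. For $\theta>0$, multiplying out shows that
\begin{equation}\label{inverse}
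(\mathcal L+\theta\hat\nu\nu^\top)^{-1}=\theta^{-1}\one\one^\top+(\mathrm{Id}-\one\nu^\top)\,G\,(\mathrm{Id}-\hat\nu\one^\top).
\end{equation}
Letting $v\uparrow1$ in \eqref{first} gives $EG_N(X_{H_b},y)=EH_b$ for $y\in b$. The same identity holds for the reversal, and pairing the two shows that both chains have the same $EH_b$. The laws $\nu,\hat\nu$ are within $O(L^2/N^2)$ of the hitting distributions from a uniform point, and $|G_N|=O(n)$. So the entries of \eqref{inverse} are
\[
G_N(x,y)+\theta^{-1}-EH_b+O(nL^2/N^2).
\]
Taking $y$ good, we also get $EH_b\ge n-\log(2L^2)-\Xi$.

We claim that $-\mathcal L(x,y)\ge c\,\hat\nu(x)\nu(y)$ for $x\ne y$, with $c>0$ independent of $L$. Let $\partial$ be the set of points outside $b^+$ within jump range of $b^+$. Every path from outside $b^+$ to $b$ visits $\partial$. Chaining the Harnack inequality along $\partial$ therefore gives $P^{x'}(X_{H_b}=y)\ge c\nu(y)$ for all $x'\in\partial$, and likewise for the reversal.

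Let $\mathsf e(x)$ be the stationary rate of excursions from $b$ that start at $x$ and leave $b^+$. The Markov property at the exit from $b^+$ gives $-\mathcal L(x,y)\ge c\,\mathsf e(x)\nu(y)$. Read backwards, the same excursions are excursions of the reversed chain that end at $x$. Hence $\mathsf e(x)\ge c\,\hat\nu(x)\sum_{x'}\mathsf e(x')$. The last sum is the Dirichlet energy of a function that equals one on $b$ and zero off $b^+$, so it is at least $c$ by (A1). This proves the claim.

Choose $\theta^{-1}:=EH_b-n+l\ge C_1-\Xi-1$. For $C_1$ large, $\mathcal L+\theta\hat\nu\nu^\top$ has non-positive off-diagonal entries, row sums $\theta\hat\nu$ and column sums $\theta\nu$. Use the negated off-diagonal entries as rates within $b$, the row sums as rates to $\varrho$, and the column sums as rates from $\varrho$. This defines a network with Green function \eqref{inverse}.
\end{proof}

\subsection{Sparse families of boxes}
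Fix $z$ and $B$, write $Z:=Z_\Sigma$, and let $V$ be the set of good vertices in $V_{t_N(z)}\cap NB$. Fix $R$ large in terms of $C_1$ and $\Xi$.

Mark the vertices of $\T_N$ independently, and independently of $X$. \emph{Retain} a marked vertex if no other marked vertex lies within distance $RL$. There is $p_0\in(0,1)$, independent of $L$, such that for each $p\in(0,p_0]$ the marking probability can be chosen to make the retention probability $p/L^2$. The boxes $b=x_b+Q_L$ with retained corners $x_b$ are disjoint. Let $\mathcal T$ be their union.

Let $A_b$ be the set of good vertices in $b\cap NB$; boxes with $A_b=\emptyset$ are ignored. We will use the networks with Green functions $(1\pm n^{-1/2})G_b$. For either sign, let $\psi_b(Y)$ be the probability that $A_b$ is not covered at root time $Y^2/2$. A union bound gives $\psi_b(Y)\le e^l\exp\{-Y^2/(2(l+\Xi+1))\}$. This implies \eqref{dom}, with $D$ independent of $L$.

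By inclusion-exclusion and \eqref{lip}, for $b\subseteq NB$ the number $\alpha_b$ is, up to $o(1)$, a bounded continuous function of the pattern in (A3). Retention is finitely dependent. So (A3) and Chebyshev's inequality provide $\kappa_L$, independent of $p$, $z$, $B$ and the sign, such that
\begin{equation}\label{LLN}
e^{l-n}\sum_{b\colon x_b/N\in S}\alpha_b\ \longrightarrow\ p\,\kappa_L\,|S\cap B|\quad\text{in probability}
\end{equation}
for every rectangle $S$. Good vertices have positive density, so $\kappa_L\in(0,\infty)$.

\begin{proposition}\label{prop-sparse}
For every small $\eps>0$ there is $L_0$ such that, for all $L\ge L_0$, $p\le p_0$, $z$ and $B$,
\begin{align}
\liminf_{N\to\infty}P(V\cap\mathcal T=\emptyset)&\ge\E\exp\bigl\{-e^{-z}\bigl(p\kappa_LZ(B)+\eps Z(\T)\bigr)\bigr\}-C\sqrt\eps,\label{low}\\
\limsup_{N\to\infty}P(V\cap\mathcal T=\emptyset)&\le\E\exp\bigl\{-e^{-z}p\kappa_LZ(B)\bigr\}+C\sqrt\eps .\label{up}
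\end{align}
\end{proposition}

\begin{proof}
We condition on $\mathcal T$. Passing to subsequences, we may assume that \eqref{LLN} holds almost surely.

\smallskip\noindent\emph{Step 1: The macroscopic layer.}
Let $S_1,\dots,S_J$ be the dyadic squares of a large level $\lambda_0$, which we call \emph{cells}. Assign each box to the cell containing $x_b/N$, and pick points $x_i\in S_i$. Put $m:=\lambda_0-m_1$. Here $m_1$ depends only on $\eps$ and $\Xi$, and is so large that
\begin{equation}\label{osc}
|\Gamma_m(x-y)-\Gamma_m(x_i-x_j)|\le\eps,\qquad x\in S_i,\ y\in S_j .
\end{equation}
We choose $L_0$ after $m_1$. With $L$ fixed, we then let $N\to\infty$ followed by $\lambda_0\to\infty$.

Note that $|S_i|e^{v_m}$ is bounded above and below uniformly in $\lambda_0$. So \eqref{DRSV} gives
\begin{equation}\label{small}
|S_1|\max_\T|\mathsf z_m|\to0\quad\text{in probability as }\lambda_0\to\infty .
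\end{equation}
The bounds below hold for every choice of the $x_i$, and we will average them over independent uniform $x_i\in S_i$. Let $\theta_i\ge0$ be bounded, stationary and finitely dependent weights, uniformly in $\lambda_0$. Assume they are independent of everything else and have a fixed mean $\bar\theta$. By \eqref{small}, the conditional variance of the next sum given $\phi_m$ tends to zero. Therefore
\begin{equation}\label{riemann}
\sum_i\theta_i\,|S_i\cap B|\,\mathsf z_m(x_i)\ \xrightarrow{\ \rm law\ }\ \bar\theta\,Z(B),
\end{equation}
jointly for $B$ and $\T$. Below, $\mathsf g$ is an independent standard normal variable.

\smallskip\noindent\emph{Step 2: A less correlated model.}
Put $\M_{ij}:=\Gamma_m(x_i-x_j)+2\eps$. This matrix is positive definite. Since $\M-2\eps\one\one^\top$ is positive semi-definite, $\one\cdot\M^{-1}\one\le1/(2\eps)$.

In each cell, form a tree whose leaves are the boxes, with splitting depths $\lambda(x_b,x_{b'})-\lambda_0$ and height $k:=n-l-\M_{ii}+5\eps$. The corners are $RL$-separated, so $k$ exceeds all splitting depths. Attach the network with Green function $(1+n^{-1/2})G_b$ to the leaf $b$. Let $A:=\bigcup_bA_b$ and
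\[
f(y):=5\eps+n^{-1/2}\bigl(G_b(y,y)-c_1\bigr),\qquad y\in A_b .
\]
We check that $\varsigma\Delta\ge n^{-2/3}$.
\begin{itemize}
\item In one box, $\Delta(x,y)=n^{-1/2}(G_b(x,y)-G_b(y,y)+c_1)+O(1/N)$. This has the required sign and size by Lemma~\ref{lem-basic}.
\item For different boxes of one cell, $G'+\M\le\lambda(x_b,x_{b'})-m_1+C$. By \eqref{log} this is at most $G_N-1$ once $m_1$ is large.
\item For different cells and $\lambda_0$ large, we have $G_N(x,y)\ge\Gamma_m(\frac{x-y}N)-\eps-o(1)$. This follows from \eqref{log} if $|x-y|/N$ is small enough in terms of $m$, and from (A2) and \eqref{Gm} otherwise. With \eqref{osc} we get $\Delta\le-\eps+o(1)$.
\end{itemize}

Let $P_i$ be the probability, given $\Phi$, that network $i$ leaves a vertex of $A$ unvisited at root time $t_i^\star$. Proposition~\ref{prop-gauss} yields
\begin{equation}\label{prod}
\liminf_{N\to\infty}P(V\cap\mathcal T=\emptyset)\ge\liminf_{N\to\infty}\E\prod_i(1-P_i)-C\sqrt\eps .
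\end{equation}
Write $\Phi_i=-\phi_m(x_i)-\sqrt{2\eps}\,\mathsf g$. The tree in cell $i$ has $T=n-v_m+3\eps$. By \eqref{LLN}, as $N\to\infty$,
\[
h\to\mathsf h_m(x_i)-3\sqrt2\,\eps-\sqrt{2\eps}\,\mathsf g+z/\sqrt2,\qquad \mathfrak a\to p\kappa_L|S_i\cap B|\,e^{v_m-3\eps}.
\]
By \eqref{DRSV}, all these limits of $h$ exceed $h_0$, and are $(1+o(1))\mathsf h_m(x_i)$, with probability tending to one as $\lambda_0\to\infty$. Apply Lemma~\ref{lem-sharp}(1) with accuracy $\eps(1\wedge\inf_{\lambda_0}|S_i|e^{v_m})$. For $L\ge L_0$, on that event,
\[
\limsup_{N\to\infty}P_i\le e^{-z+C\eps+2\sqrt\eps\,\mathsf g}\bigl(p\kappa_L|S_i\cap B|+\eps|S_i|\bigr)\mathsf z_m(x_i).
\]
These bounds are uniformly small by \eqref{small}. Insert them in \eqref{prod}, average over the $x_i$, and use \eqref{riemann} with $\theta_i=1$. Since $x\mapsto\exp\{-e^x\}$ is $1$-Lipschitz, removing the factor $e^{C\eps+2\sqrt\eps\,\mathsf g}$ costs $O(\sqrt\eps)$. This proves \eqref{low}.

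\smallskip\noindent\emph{Step 3: A more correlated model.}
For \eqref{up} we are free to discard boxes. First discard those whose rescaled corner is within $\eps e^{-\lambda_0/2}$ of the boundary of its cell. By \eqref{LLN}, this removes in the limit a fraction $O(\eps)$ of $\sum_b\alpha_b$ in each cell of $B$.

Next, in each cell, consider a translate of the dyadic grid. Put $\ell(\lambda):=1+(\lambda-\lambda_0)\wedge(n-\lambda)$. For every level $\lambda\in(\lambda_0,n]$, discard the boxes whose rescaled corner is within $\eps\,\ell(\lambda)^{-2}e^{-\lambda/2}$ of a translated grid line of level $\lambda$. Under a uniformly random translation, each box is discarded with probability $O(\eps)$. We fix, for each cell and each $N$, a translation that removes a fraction $O(\eps)$ of $\sum_b\alpha_b$.

Let $\mathsf g_j$ be i.i.d.\ standard normals and let $D_1:=m_1+2\log(1/\eps)$. Define $\Phi_i':=\sqrt{D_1}\sum_j\mathsf g_j$, where the sum is over the cells $S_j$ within distance $e^{-m/2}$ of $S_i$. The variance $D_2$ of $\Phi_i'$ does not depend on $\lambda_0$. Put
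\[
\M_{ij}:=\Gamma_m(x_i-x_j)+\operatorname{Cov}(\Phi_i',\Phi_j')+2\eps,\qquad k:=n-l-\M_{ii}.
\]
Remaining boxes in different cells are at rescaled distance at least $\eps e^{-\lambda_0/2}$. At such distances the integral in \eqref{Gm} is at most $D_1$, and it vanishes beyond distance $e^{-m/2}$. So (A2) and \eqref{osc} give $\M_{ij}\ge G_N+\eps-o(1)$ between different cells.

For two remaining boxes $b,b'$ in one cell, let $\lambda$ be the largest level of a translated square containing both corners, or $\lambda_0$ if that is larger. Let the boxes split at depth
\[
s(b,b'):=\min\bigl\{\lambda-\lambda_0+4\log\ell(\lambda)+C_2,\ k-1\bigr\}.
\]
This is non-decreasing in $\lambda$ over the range that occurs, because $n-\lambda\ge2\log L$ there. It therefore defines a tree of height $k$.

For $x\in b$ and $y\in b'$ we have both $|x-y|\ge c\eps\,\ell(\lambda)^{-2}e^{-\lambda/2}N$ and $|x-y|\ge RL/2$. Hence, by \eqref{log}, $s(b,b')+\M_{ii}\ge G_N(x,y)+1$ for good $x,y$. For the first entry of the minimum this holds with $C_2=C_2(\eps,\Xi)$, and for the second it holds by the choice of $R$.

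Now suppose that $s(b,b')\ge s$. Since $T=n-\lambda_0+O(1)$, this forces
\[
\lambda-\lambda_0\ge s-8\log\bigl(2+s\wedge(T-s)\bigr)-O(1).
\]
A square of level $\lambda$ contains $O(e^{n-\lambda}/L^2)=O(e^{k+\lambda_0-\lambda})$ corners. So the hypothesis of Lemma~\ref{lem-sharp}(2) holds, with $D$ independent of $L$ and $\lambda_0$.

Attach the network with Green function $(1-n^{-1/2})G_b$ to each leaf, and put $f(y):=-n^{-1/2}(G_b(y,y)-c_1)$. The computation of Step 2 within boxes, together with the two bounds just proved, gives $\varsigma\Delta\le-n^{-2/3}$. Proposition~\ref{prop-gauss} yields
\[
\limsup_{N\to\infty}P(V\cap\mathcal T=\emptyset)\le\limsup_{N\to\infty}\E\exp\Bigl\{-\sum_iP_i\Bigr\}.
\]
Write $\Phi_i=-\phi_m(x_i)-\Phi_i'-\sqrt{2\eps}\,\mathsf g$. Put $\theta_i:=e^{\sqrt2\Phi_i'-D_2}1_{\{|\Phi_i'|\le D_3\}}$, with $D_3$ so large that $\bar\theta\ge1-\eps$. This time $T=n-\M_{ii}$, and
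\[
h\to\sqrt2\,\M_{ii}+\Phi_i+z/\sqrt2,\qquad \liminf\mathfrak a\ge(1-C\eps)\,p\kappa_L|S_i\cap B|\,e^{\M_{ii}}.
\]
By \eqref{DRSV} and Lemma~\ref{lem-sharp}(2), with probability tending to one as $\lambda_0\to\infty$,
\[
\liminf_{N\to\infty}P_i\ge e^{-z-C\eps+2\sqrt\eps\,\mathsf g}\,p\kappa_L\,\theta_i\,|S_i\cap B|\,\mathsf z_m(x_i)\qquad\text{for all }i .
\]
Averaging over the $x_i$ and using \eqref{riemann} proves \eqref{up}.
\end{proof}

\subsection{Removing the sparseness}

\begin{proof}[Proof of Theorem~\ref{thm-main}]
Let $\mathcal N_N$ be the largest size of a $\sqrt N$-separated subset of $V$. Off the event in Corollary~\ref{cor-pairs}, the set $V$ consists of $\mathcal N_N=O(r^2)$ clusters of diameter less than $r$, at mutual distances exceeding $N/r$. Given $V$, these clusters meet $\mathcal T$ independently, each with probability $p+O(r/L)$. Hence
\[
\lim_{L\to\infty}\limsup_{N\to\infty}\bigl|P(V\cap\mathcal T=\emptyset)-E(1-p)^{\mathcal N_N}\bigr|=0 .
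\]
Let $\kappa^\Xi\in[0,\infty]$ be a limit point of $\kappa_L$ as $L\to\infty$. If $\kappa^\Xi=\infty$, then \eqref{up} with $B=\T$ forces $P(V=\emptyset)\to0$ for every $z$. This contradicts Corollary~\ref{cor-defect}, so $\kappa^\Xi<\infty$. Proposition~\ref{prop-sparse} now gives
\[
\lim_{N\to\infty}E\,w^{\mathcal N_N}=\E\exp\bigl\{-(1-w)\kappa^\Xi e^{-z}Z(B)\bigr\},\qquad w\in[1-p_0,1).
\]
All these functions of $w$ are analytic and bounded by one in the unit disc. By Vitali's theorem the convergence extends to $w=0$, so
\begin{equation}\label{good}
\lim_{N\to\infty}P(V=\emptyset)=\E\exp\bigl\{-\kappa^\Xi e^{-z}Z(B)\bigr\}.
\end{equation}
In particular, the limit point $\kappa^\Xi$ is unique. To see that it is positive, take $B=\T$ in \eqref{up}, fix a small $\eps$ and $L\ge L_0$, and let $z$ be very negative. As $\kappa_L>0$, the limit in \eqref{good} is then less than one.

The set $V$ increases with $\Xi$, and therefore so does $\kappa^\Xi$. By Corollary~\ref{cor-defect}, the left side of \eqref{good} is at least $1-Ce^{-z/\sqrt2}$ uniformly in $\Xi$. Thus $\kappa:=\lim_{\Xi\to\infty}\kappa^\Xi$ is finite. The same corollary shows that the vertices that are not good can be neglected as $\Xi\to\infty$, and \eqref{main} follows.

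The law of $\tcov$ is the case $B=\T$. The final assertion of the theorem holds for each $\kappa_L$, and hence for $\kappa$.
\end{proof}

\section{Examples}\label{sec-ex}

It remains to check admissibility. In both examples, the difference $\log n-\log\log N=\log2$ is absorbed into the constant.

\subsection{Centered walks}

\begin{proof}[Proof of Theorem~\ref{thm-walk}]
Speed up the walk by $\Theta:=N^2/(2\pi\sqrt{\det\Sigma})$. The bounds on the rates in (A1) are clear. The Harnack inequality holds for all irreducible, centered, finitely supported walks on $\Z^2$; see Alexopoulos~\cite{Ale}.

Let $\hat{\mathsf p}$ be the characteristic function of $\mathsf p$. Then
\[
G_N(0,x)=\frac1\Theta\sum_{w\in\T_N\smallsetminus\{0\}}\frac{e^{-2\pi iw\cdot x/N}}{1-\hat{\mathsf p}(2\pi w/N)},\qquad
\frac1{1-\hat{\mathsf p}(\vartheta)}=\frac{2\chi(\vartheta)}{\vartheta\cdot\Sigma\vartheta}+\mathsf r(\vartheta).
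\]
Here $\chi$ is a smooth even cutoff around the origin, while $\mathsf r$ is continuous off the origin and is $O(1/|\vartheta|)$.

The first term contributes $\int_{\R^2}\Gamma(\frac{x-x'}N)\varphi(x')\,dx'$, where $\varphi$ is a Schwartz function of integral one. The second contributes a Riemann sum for a Fourier coefficient of the integrable function $\mathsf r$. This sum is bounded and converges for fixed $x$. Approximating $\mathsf r$ by trigonometric polynomials shows that it tends to zero uniformly in $|x|\ge\delta N$.

It follows that (A2) holds with a constant $\xi_N$. Moreover, $G_N(0,x)-n$ converges for each fixed $x$, which gives (A3).
\end{proof}

\subsection{Random conductances}
We use three known results. Write $\mathcal Q^{\rm c}$ for the generator of the walk before rescaling.
\begin{enumerate}
\item[(R1)] (Delmotte~\cite{Del}) For uniformly elliptic conductances, the elliptic Harnack inequality holds, and the heat kernel obeys Gaussian bounds and H\"older estimates. All constants depend only on the ellipticity bounds.
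\item[(R2)] (K\"unnemann~\cite{Kun}) Under diffusive scaling, $\mathcal Q^{\rm c}$ homogenizes to $\sigma$ times the Laplacian: solutions of the discrete Poisson equation with continuous data converge in $L^2$ to those of the homogenized equation. This property is local and so applies on the torus.
\item[(R3)] (Dario and Gu~\cite{DG}) For i.i.d.\ uniformly elliptic conductances on $\Z^2$ there are functions $\mathsf a_y$ and radii $\mathcal M_y$, stationary in $y$, with the following properties. We have $\mathcal Q^{\rm c}\mathsf a_y=4\pi\sigma1_{\{y\}}$, the radius $\mathcal M_y$ has a stretched exponential tail, and
\[
\bigl|\mathsf a_y(x)-\log|x-y|^2\bigr|\le C|x-y|^{-1/2}\qquad\text{for }|x-y|\ge\mathcal M_y .
\]
\end{enumerate}

\begin{proof}[Proof of Theorem~\ref{thm-rcm}]
Speed up the walk by $N^2/(4\pi\sigma)$ and let $\mathcal Q$ be the resulting generator. It suffices to show that every subsequence has a further subsequence along which the chains are a.s.\ admissible, with $\Sigma=\mathrm{Id}$ and with the same deterministic limit laws in (A3). We may thus treat convergence in probability as almost sure.

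Condition (A1) follows from (R1). By (R2), $G_N$ converges weakly to $\Gamma$. By (R1), it is bounded and equicontinuous on the macroscopic scale away from the diagonal. This gives the first part of (A2).

Divide $\T$ into sixteen squares of side $1/4$. For each of them, extend the conductances in the concentric square of side $3/4$ to an i.i.d.\ environment on $\Z^2$. Use this environment to define $\mathsf a_y$ and $\mathcal M_y$ for $y/N$ in the small square. Then $\max_y\mathcal M_y\le\sqrt N$ for large $N$.

In the ball of radius $N/5$ about $y$, the function $u:=G_N(\cdot,y)+\mathsf a_y-n$ solves $\mathcal Qu=1$. Let $\Gamma^\circ(x):=\Gamma(x)+\log|x|^2$, which is continuous at the origin. For $|x-y|\ge\delta N$ we already know that $u(x)=\Gamma^\circ(\frac{x-y}N)+o(1)$. The expected exit time from a ball of radius $\delta N$ is $O(\delta^2)$. Optional stopping followed by $\delta\downarrow0$ therefore gives
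\begin{equation}\label{rcm}
G_N(x,y)=n-\mathsf a_y(x)+\Gamma^\circ\bigl(\tfrac{x-y}N\bigr)+o(1)\qquad\text{uniformly in }|x-y|\le N/5 .
\end{equation}

Inside the ball of radius $\mathcal M_y$ about $y$, the function $\mathsf a_y$ is the harmonic extension of its boundary values minus $4\pi\sigma$ times the Dirichlet Green function. The latter is $O(\log(2+\mathcal M_y))$ by Rayleigh monotonicity. Hence \eqref{log} holds with $\xi_N(y):=\lceil C\log(2+\mathcal M_y)\rceil$ for a deterministic $C$. This variable has all exponential moments.

By \eqref{rcm}, the pattern in (A3) is, up to $o(1)$, a stationary function of the environment in each of the sixteen squares. The ergodic theorem now gives both the moment bound in (A2) and condition (A3).
\end{proof}

\begin{thebibliography}{99}
\small
\bibitem{Abe} Y. Abe, Second-order term of cover time for planar simple random walk, \emph{J. Theoret. Probab.} 34 (2021).
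\bibitem{AB} Y. Abe and M. Biskup, Exceptional points of two-dimensional random walks at multiples of the cover time, \emph{Probab. Theory Related Fields} 183 (2022).
\bibitem{ABL} Y. Abe, M. Biskup and S. Lee, Exceptional points of discrete-time random walks in planar domains, \emph{Electron. J. Probab.} 28 (2023).
\bibitem{Ale} G. Alexopoulos, Random walks on discrete groups of polynomial volume growth, \emph{Ann. Probab.} 30 (2002).
\bibitem{BK} D. Belius and N. Kistler, The subleading order of two dimensional cover times, \emph{Probab. Theory Related Fields} 167 (2017).
\bibitem{BRZ19} D. Belius, J. Rosen and O. Zeitouni, Barrier estimates for a critical Galton-Watson process and the cover time of the binary tree, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 55 (2019).
\bibitem{BRZ20} D. Belius, J. Rosen and O. Zeitouni, Tightness for the cover time of the two dimensional sphere, \emph{Probab. Theory Related Fields} 176 (2020).
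\bibitem{Bra} M. Bramson, Convergence of solutions of the Kolmogorov equation to travelling waves, \emph{Mem. Amer. Math. Soc.} 44 (1983).
\bibitem{BDZ} M. Bramson, J. Ding and O. Zeitouni, Convergence in law of the maximum of the two-dimensional discrete Gaussian free field, \emph{Comm. Pure Appl. Math.} 69 (2016).
\bibitem{CLS} A. Cortines, O. Louidor and S. Saglietti, A scaling limit for the cover time of the binary tree, \emph{Adv. Math.} 391 (2021).
\bibitem{DG} P. Dario and C. Gu, Quantitative homogenization of the parabolic and elliptic Green's functions on percolation clusters, \emph{Ann. Probab.} 49 (2021).
\bibitem{Del} T. Delmotte, Parabolic Harnack inequality and estimates of Markov chains on graphs, \emph{Rev. Mat. Iberoamericana} 15 (1999).
\bibitem{DPRZ} A. Dembo, Y. Peres, J. Rosen and O. Zeitouni, Cover times for Brownian motion and random walks in two dimensions, \emph{Ann. of Math.} 160 (2004).
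\bibitem{DRZ21} A. Dembo, J. Rosen and O. Zeitouni, Limit law for the cover time of a random walk on a binary tree, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 57 (2021).
\bibitem{DRZ26} A. Dembo, J. Rosen and O. Zeitouni, Limit law for Brownian cover time of the two dimensional torus, arXiv:2610.03555.
\bibitem{Ding} J. Ding, On cover times for 2D lattices, \emph{Electron. J. Probab.} 17 (2012).
\bibitem{DLP} J. Ding, J. R. Lee and Y. Peres, Cover times, blanket times, and majorizing measures, \emph{Ann. of Math.} 175 (2012).
\bibitem{DRoyZ} J. Ding, R. Roy and O. Zeitouni, Convergence of the centered maximum of log-correlated Gaussian fields, \emph{Ann. Probab.} 45 (2017).
\bibitem{DA} Q. Ding and V. Anantharam, The density formula approach for non-reversible isomorphism theorems, with applications, arXiv:2503.12859.
\bibitem{DRSV} B. Duplantier, R. Rhodes, S. Sheffield and V. Vargas, Critical Gaussian multiplicative chaos: convergence of the derivative martingale, \emph{Ann. Probab.} 42 (2014).
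\bibitem{Eis} N. Eisenbaum, Inequalities for permanental processes, \emph{Electron. J. Probab.} 18 (2013).
\bibitem{Gor} Y. Gordon, Some inequalities for Gaussian processes and applications, \emph{Israel J. Math.} 50 (1985).
\bibitem{Kah} J.-P. Kahane, Une in\'egalit\'e du type de Slepian et Gordon sur les processus gaussiens, \emph{Israel J. Math.} 55 (1986).
\bibitem{Kun} R. K\"unnemann, The diffusion limit for reversible jump processes on $\Z^d$ with ergodic random bond conductivities, \emph{Comm. Math. Phys.} 90 (1983).
\bibitem{LS} O. Louidor and S. Saglietti, A limit in law for the cover time and last visited vertex of wired planar domains, arXiv:2602.21277.
\bibitem{Mad} T. Madaule, Maximum of a log-correlated Gaussian field, \emph{Ann. Inst. Henri Poincar\'e Probab. Stat.} 51 (2015).
\bibitem{Mat} P. Matthews, Covering problems for Markov chains, \emph{Ann. Probab.} 16 (1988).
\bibitem{Pow} E. Powell, Critical Gaussian multiplicative chaos: a review, \emph{Markov Process. Related Fields} 27 (2021).
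\bibitem{SZ} F. Schweiger and O. Zeitouni, The maximum of log-correlated Gaussian fields in random environment, \emph{Comm. Pure Appl. Math.} 77 (2024).
\bibitem{Zhai} A. Zhai, Exponential concentration of cover times, \emph{Electron. J. Probab.} 23 (2018).
\bibitem{Zhou} Y. Zhou, A limit law for the cover time of the two-dimensional discrete torus, arXiv:2610.01852.
\end{thebibliography}

\end{document}
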